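\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Sturmian ground states and the complete devil's staircase in the Falicov--Kimball chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the neutral ground states of the one-dimensional Falicov--Kimball model for every coupling $U\ge 4$ and every density. On any finite ring the ions take the most homogeneous arrangement. In infinite volume the ground-state measure is unique; it is periodic at rational densities and Sturmian at irrational ones. The density is a complete devil's staircase as a function of the chemical potential. Most homogeneous ground states were previously established only at rational densities, for couplings above a threshold which grows with the denominator. We bound the energy from below by a non-frustrated Hamiltonian which charges forbidden patterns. No expansion in $1/U$ is used.
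\end{abstract}

\section{Introduction}

A basic question in the theory of solids is whether itinerant electrons can by themselves force ions into an ordered arrangement, and whether that order has to be periodic. The simplest setting for it is the Falicov--Kimball model \cite{FK}. Spinless electrons hop between neighboring sites of a lattice and are attracted, with strength $U$, by classical ions on the same site. There is no other interaction. Kennedy and Lieb \cite{KL}, see also \cite{BS}, proved that when both species have density $1/2$, the ions form a chessboard. Here we consider the neutral chain, with equally many electrons and ions, at an arbitrary density $\rho$.

The expected answer goes back to the numerical work of Freericks and Falicov \cite{FF} and was developed in \cite{GLM,GUJ}. Unless $U$ is small, the ions should be spread as evenly as the lattice allows, and the density should be a devil's staircase as a function of the chemical potential. The closest rigorous result is that of Lemberger \cite{Lem}: for $\rho=p/q$ the most homogeneous configuration is the ground state, provided that $U$ exceeds a threshold which grows with $q$. See \cite{GM} for a review. At a fixed coupling this covers finitely many densities, and no irrational one. Micheletti, Harris and Yeomans \cite{MHY} computed the many-ion interactions to leading order in $1/U$ and argued on this basis that the staircase is complete. As far as we know, it has remained open whether there is even one value of $U$ at which this picture holds for all densities.

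We prove that it holds for every $U\ge4$, the hopping amplitude being $1$. This is the whole range in which the bands of the empty and of the fully occupied chain do not overlap. In particular, this translation-invariant nearest-neighbor model has quasicrystalline ground states.

Our results are related to the work of van Enter, Koivusalo and Mi\k{e}kisz \cite{EKM}. They describe a Sturmian system by a list of forbidden patterns, and obtain it as the ground state of a Hamiltonian which gives each of these patterns a positive energy. Since such a Hamiltonian is not frustrated, the sizes of its couplings are irrelevant. Only their signs matter. In our model the electrons induce a frustrated interaction among arbitrarily many ions, whose long-range terms are hard to compute at fixed $U$. We show that at fixed density the excess energy dominates a Hamiltonian of the kind introduced in \cite{EKM}.

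In the proof, we remove forbidden patterns one at a time. The gain in energy is an oscillatory integral over complex energies. Its main part is the integral of $1/t^2$, where $t$ is a polynomial with real zeros. This is the value of a log-concave probability density at its mean, up to a positive factor, and so it can be bounded from below uniformly in the degree of $t$.

Section 2 introduces the model and the forbidden patterns. In Section 3 we choose the line of integration, and in Section 4 we estimate the gain. The main results, Theorems \ref{thm:ring}, \ref{thm:measure} and \ref{thm:stairs}, are in Section 5. Section 6 lists what remains open.

\section{Ion configurations and forbidden patterns}

An ion configuration on a ring of $L$ sites is a word $w\in\{0,1\}^L$, read cyclically. We write $|w|=L$ for its length and $N(w)$ for the number of its $1$'s (ions). The one-electron Hamiltonian is
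\[
(h_w\psi)(n)=-\psi(n+1)-\psi(n-1)-Uw_n\psi(n),\qquad n\in\Z/L\Z .
\]
The same formula defines $h_w$ on $\ell^2(\Z)$ for $w\in\{0,1\}^{\Z}$. \emph{Throughout the paper $U\ge4$.}

\begin{definition}
The {\bf neutral energy} $E(w)$ of a configuration on a ring is the sum of the $N(w)$ lowest eigenvalues of $h_w$.
\end{definition}

The hopping term has norm at most $2$. Hence the $N(w)$ lowest eigenvalues lie in $[-U-2,-U+2]$ and the others in $[-2,2]$. It follows that
\[
E(w)=\tr f(h_w)-\tfrac U2N(w),\qquad f(s)=\min(s+\tfrac U2,0).
\]
For a translation-invariant probability measure $\mu$ on $\{0,1\}^\Z$, with density $\rho(\mu)=\mu(w_0=1)$, the energy per site is therefore
\[
\cE(\mu)=\int\langle\delta_0,f(h_w)\delta_0\rangle\,d\mu(w)-\tfrac U2\rho(\mu).
\]
We say that rings $w^{(n)}$ converge to $\mu$ if their lengths tend to infinity and the frequency of every word $v$ tends to its probability $\mu[v]$. Approximating $f$ uniformly by polynomials, we then get
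\begin{equation}\label{eq:limit}
E(w^{(n)})/|w^{(n)}|\to\cE(\mu).
\end{equation}
The same approximation shows that $\cE$ is weakly continuous. Every $\mu$ is a limit of rings, because periodic measures are dense.

\begin{definition}
A finite word $v$ is {\bf forbidden at density $\rho$} if $\bigl|N(v)-\rho|v|\bigr|\ge1$.
\end{definition}

We use the following classical fact \cite{MH}; see \cite{EKM} for equivalent descriptions. The bi-infinite sequences without forbidden words form a Sturmian system if $\rho$ is irrational, and a single periodic orbit if $\rho$ is rational. They are called {\bf most homogeneous}. They carry exactly one translation-invariant probability measure $\mu_\rho$. This is the law of
\[
w_n=\lfloor (n+1)\rho+\phi\rfloor-\lfloor n\rho+\phi\rfloor
\]
with $\phi$ uniform in $[0,1)$, so it depends continuously on $\rho$. We put $\cE_*(\rho)=\cE(\mu_\rho)$.

\begin{remark}\label{rem:distances}
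The patterns charged in \cite{EKM} are a run of $\lceil1/\rho\rceil$ empty sites, and two ions at a {\bf forbidden distance}, that is, at a distance $d$ with $|d-j/\rho|\ge1$ for all $j\ge1$. The run is a forbidden word. Two ions at a forbidden distance, with $j-1$ ions between them, also produce one. If $d\le j/\rho-1$, take the word of length $d+1$ which begins and ends with them. If $d\ge j/\rho+1$, take the word strictly between them.
\end{remark}

We will remove forbidden words scale by scale, along the following tree.

\begin{definition}
The {\bf Christoffel pairs} are the pairs of words generated from $(0,1)$ by the rule that $(A,B)$ has the two children $(A,AB)$ and $(AB,B)$. Their members are the {\bf Christoffel words}.
\end{definition}

Write $\rho_C=N(C)/|C|$. We need three standard properties \cite{BLRS}. For every pair, $\rho_B-\rho_A=1/(|A||B|)$. Every rational number in $[0,1]$ is the density of exactly one Christoffel word. Finally,
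\begin{equation}\label{eq:prefix}
\text{the first $n$ letters of a Christoffel word $C$ contain $\lfloor n\rho_C\rfloor$ ions.}
\end{equation}
Thus the most homogeneous configurations on rings are the translates of powers of Christoffel words.

\begin{example}[Fibonacci sequences]
The pairs with $\rho_A<\rho<\rho_B$ for $\rho=(3-\sqrt5)/2$ are $(0,1)$, $(0,01)$, $(001,01)$, $(001,00101)$, and so on. The simplest case of the move used below is $AABB\to ABAB$. For the first two pairs it reads $0011\to0101$ and $000101\to001001$. The first move removes the forbidden distance $1$ and the second removes three consecutive empty sites.
\end{example}

\section{Trace polynomials and the choice of the Fermi level}

Put
\[
M(0)=\begin{pmatrix}z&-1\\1&0\end{pmatrix},\qquad
M(1)=\begin{pmatrix}U-z&1\\-1&0\end{pmatrix}.
\]
Up to sign, these are the transfer matrices at energy $-z$. Let $M(w)$ be their product along $w$, and let $\Delta_w(z)=\tr M(w)$. The usual formula for periodic Jacobi matrices gives
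\begin{equation}\label{eq:det}
P_w(z):=(-1)^{N(w)}\det(h_w+z)=\Delta_w(z)-2(-1)^{N(w)}.
\end{equation}
If a flux $\theta$ is put through the ring, the last term is multiplied by $\cos\theta$. Taking $\theta=\pi/2$, we see that \emph{all zeros of $\Delta_w$ are real and lie in $[-2,U+2]$}. The leading term of $\Delta_w$ is $(-1)^{N(w)}z^{|w|}$.

To a Christoffel pair we attach the polynomials
\[
x=\Delta_A,\qquad y=\Delta_B,\qquad t=\Delta_{AB}.
\]
For $(0,1)$ they are $z$, $U-z$ and $z(U-z)+2$. By the Cayley--Hamilton theorem, the triples of the two children are
\begin{equation}\label{eq:children}
(x,\,t,\,xt-y)\qquad\text{and}\qquad(t,\,y,\,yt-x).
\end{equation}
By induction, every pair satisfies
\begin{equation}\label{eq:fricke}
x^2+y^2+t^2-xyt=U^2+4,
\end{equation}
or equivalently $(2t-xy)^2=(x^2-4)(y^2-4)+4U^2$. This is the trace-map invariant of \cite{KKT,BIST}. We also recall Fricke's theorem: the trace of a word in two matrices of $SL_2(\mathbb C)$ is a polynomial, depending only on the word, in their traces and the trace of their product. So for a word $w$ in $A$ and $B$ we may compute $\Delta_w$ from any two matrices of determinant $1$ with the right $x,y,t$.

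For $s\ge2$ let $\Lambda(s)\ge1$ be the solution of $\Lambda+1/\Lambda=s$. We use the Chebyshev polynomials $S_{-1}=0$, $S_0=1$, $S_{k+1}(s)=sS_k(s)-S_{k-1}(s)$.

\begin{lemma}\label{lem:gap}
For every Christoffel pair, the set $\{z\in\R: x\ge2,\ y\ge2\}$ contains $U/2$. Let $J(A,B)$ be its component containing this point.
\begin{itemize}
\item[(i)] $J(A,B)$ is contained in the intervals of both children, and on $J(A,B)$
\begin{equation}\label{eq:t}
t=\tfrac12\Bigl(xy+\sqrt{(x^2-4)(y^2-4)+4U^2}\Bigr)\ge\max(x,y)+U.
\end{equation}
\item[(ii)] Let $w$ be a concatenation of $p\ge1$ copies of $A$ and $q\ge1$ copies of $B$, in any order, and let $z\in J(A,B)$. Then $\Delta_w>\Lambda(x)^p\Lambda(y)^q$. Moreover, $h_w+z$ is invertible and has exactly $N(w)$ negative eigenvalues.
\end{itemize}
\end{lemma}

\begin{proof}
We have $J(0,1)=[2,U-2]$, and $2t>xy$ there. Suppose that $2t>xy$ on $J(A,B)$. Then \eqref{eq:fricke} gives \eqref{eq:t}, and hence the inclusions. For the child $(A,AB)$, the quantity corresponding to $2t-xy$ is $xt-2y$. It is positive on $J(A,B)$, and by \eqref{eq:fricke} it has no zero on $J(A,AB)$. So it is positive on $J(A,AB)$. The other child is treated in the same way, and (i) follows by induction.

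Let $a=\Lambda(x)$ and $b=\Lambda(y)$. By \eqref{eq:t}, $t=ab+(ab)^{-1}+k^2$ for some $k>0$. The non-negative matrices
\[
\begin{pmatrix}a&k\\0&1/a\end{pmatrix},\qquad\begin{pmatrix}b&0\\k&1/b\end{pmatrix}
\]
have the triple of traces $x,y,t$. Therefore $\Delta_w>a^pb^q+a^{-p}b^{-q}\ge2$. By \eqref{eq:det}, $h_w+z$ is invertible on $J(A,B)$, so the number of its negative eigenvalues is constant there. At $z=U/2$ this number is $N(w)$.
\end{proof}

Thus $-z$ is an admissible Fermi level for every $z\in J(A,B)$. We will place it at a critical point of $t$.

\begin{lemma}\label{lem:critical}
For every Christoffel pair other than $(0,1)$ there is $z_0\in J(A,B)$ at which
\[
t'=0,\qquad\min(x,y)\ge3,\qquad\max(x,y)\ge5,\qquad t\ge\tfrac72U,\qquad t\ge2^{|AB|}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:children}, the substitution $z\to U-z$ exchanges the triples in the two halves of the tree, with $x$ and $y$ interchanged. So we may assume that the pair is $(0,01)$ or one of its descendants. Let $W_m=0^{m-1}1$ and $y_m=\Delta_{W_m}$. From $y_{m+1}=zy_m-y_{m-1}$ we get, for $m\ge1$,
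\[
y_m=(U-z)S_{m-1}(z)+2S_{m-2}(z)=US_{m-1}(z)-\Lambda(z)^m-\Lambda(z)^{-m},
\]
the last form being valid for $z\ge2$. In particular,
\[
y_2=z(U-z)+2,\qquad y_3=z^2(U-z)+3z-U,
\]
\[
y_m(2)=mU-2,\quad y_2(3)=3U-7,\quad y_3(3)=8U-18,\quad y_4(3)=21U-47 .
\]
We have $J(0,W_2)=[2,U]$. At $z=\sqrt{U^2+4}$ we have $U=\Lambda(z)-1/\Lambda(z)$, so $y_m=-2\Lambda(z)^{-m}<0$. Hence $[2,U]\subset J(0,W_m)\subset[2,\sqrt{U^2+4}\,)$ for $m\ge2$. Now \eqref{eq:t} gives
\begin{equation}\label{eq:ym}
y_m+U\le y_{m+1}\le\tfrac12\bigl(\sqrt{U^2+4}+U\bigr)y_m\le(U+\tfrac14)y_m\quad\text{on }J(0,W_m).
\end{equation}

In each case below, $z_0$ maximizes $t$ on an interval containing $3$. This yields the last two claims. Indeed, $t(3)\ge y_3(3)\ge7U/2$ by Lemma \ref{lem:gap}(i). Also $t(3)\ge2^{|AB|}$ by Lemma \ref{lem:gap}(ii) for the pair $(0,01)$, because $\Lambda(3)>2$ and $\Lambda(y_2(3))\ge\Lambda(5)>4$.

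\medskip\noindent
1) \emph{The pair is $(0,W_2)$.} The maximum of $t=y_3$ on $[2,U]$ is attained at its critical point $z_0=(U+\sqrt{U^2+9})/3\in[3,U)$. There $x=z_0\ge3$ and $y=Uz_0/3+1\ge5$.

\medskip\noindent
2) \emph{The pair is $(0,W_m)$ with $m\ge3$.} Let $z_0$ maximize $t=y_{m+1}$ on $J(0,W_m)$. The zeros of $S_m$ lie in $(-2,2)$ and have mean zero, so $S_m'/S_m\ge m/z$ for $z\ge2$ by convexity. It follows that on $[2,3]$
\[
t'=(U-z)S_m'-S_m+2S_{m-1}'>0 .
\]
Hence $x(z_0)=z_0\ge3$. Next, $t(z_0)\ge y_4(3)>5(U+\frac14)$, so $y(z_0)>5$ by \eqref{eq:ym}. In particular $z_0$ is an interior point, and $t'(z_0)=0$.

\medskip\noindent
3) \emph{The pair is $(W_{m+1},W_m)$ with $m\ge2$, or one of its descendants.} Let $z_+$ be the first point to the right of $3$ at which $y_m=3$. Let $z_-=2$ if $m\ge3$ and $z_-=3/2$ if $m=2$, and put $I=[z_-,z_+]$. We claim that
\begin{equation}\label{eq:I}
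y_m\ge3\quad\text{and}\quad y_{m+1}\ge5\qquad\text{on }I.
\end{equation}
On $[2,3]$ we have $y_m\ge y_2\ge5$. So $y_m\ge3$ on $[2,z_+]$, this interval lies in $J(0,W_m)$, and \eqref{eq:ym} applies. On $[3/2,2]$ both $y_2$ and $y_3$ increase, starting from $\frac32U-\frac14$ and $\frac54U+\frac98$ respectively. This proves \eqref{eq:I}. By Lemma \ref{lem:gap}(i), $I\subset J(W_{m+1},W_m)\subset J(A,B)$, and $\min(x,y)\ge3$, $\max(x,y)\ge5$ on $I$.

It remains to show that the maximum of $t$ on $I$ is not attained at an endpoint. Let $AB$ consist of $p$ copies of $W_m$ and $q$ copies of $W_{m+1}$. On $I$ we have
\[
\Lambda(y_m)^p\Lambda(y_{m+1})^q<t\le y_m^p\,y_{m+1}^q .
\]
The lower bound is Lemma \ref{lem:gap}(ii). The upper bound follows by induction from $t\le xy$. To see the latter, note that by \eqref{eq:children} the difference $xy-t$ equals $z$ for $(W_{m+1},W_m)$, and equals a trace of the parent pair for each descendant.

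Since $\Lambda(s)>s-\frac14$ for $s\ge5$, it suffices to find, for each endpoint $z_\pm$, a point $z_1\in I$ with
\[
y_j(z_1)\ge\max\bigl(5,\ y_j(z_\pm)+\tfrac14\bigr),\qquad j=m,m+1 .
\]
By \eqref{eq:ym} and the value of $y_3(3)$, we have $y_j(3)\ge jU+2$ for all $j\ge3$. At $z_+$ we have $y_m=3$ and $y_{m+1}\le3U+\frac34$, so $z_1=3$ works. At $z_-=2$, with $m\ge3$, we have $y_j=jU-2$, so $z_1=3$ works again. At $z_-=3/2$, with $m=2$, we take $z_1=2$, where $y_2=2U-2$ and $y_3=3U-2$.
\end{proof}

\section{The energy cost of forbidden patterns}

We begin with a bound on oscillatory integrals. It rests on Schoenberg's observation \cite{Sch} that reciprocals of polynomials with real zeros are transforms of convolutions of exponential densities. We combine it with a standard entropy bound for log-concave densities, see for example \cite{BM}. All integrals in $\tau$ are over $\R$.

\begin{lemma}\label{lem:osc}
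Let $R$ be a non-constant real polynomial whose zeros $r_j$ are all real. Let $z_0\in\R$ with $R(z_0)>0$, and put $\sigma^2=\sum_j(z_0-r_j)^{-2}$. Then $|R(z_0+i\tau)|\ge R(z_0)$, and $1/R(z_0+i\tau)$ is a positive definite function of $\tau$. If $R'(z_0)=0$, then
\[
\int\frac{d\tau}{|R(z_0+i\tau)|^2}\le\frac{\pi}{\sigma R(z_0)^2}\le\sqrt{\pi e}\int\frac{d\tau}{R(z_0+i\tau)^2}.
\]
\end{lemma}

\begin{proof}
The function
\[
\varphi(\tau)=\frac{R(z_0)}{R(z_0+i\tau)}=\prod_j\Bigl(1+\frac{i\tau}{z_0-r_j}\Bigr)^{-1}
\]
is the characteristic function of $\sum_j\xi_j/(r_j-z_0)$, where the $\xi_j$ are independent exponential variables of mean $1$. This gives the first two claims. The left inequality follows from $|\varphi|^2\le(1+\sigma^2\tau^2)^{-1}$.

The square $\varphi^2$ is the characteristic function of a continuous density $p$, with mean $-2R'(z_0)/R(z_0)=0$ and variance $2\sigma^2$. As a convolution of log-concave densities, $p$ is log-concave. By Jensen's inequality, and because the Gaussian has the largest entropy for a given variance,
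\[
\log p(0)\ge\int p\log p\ge-\tfrac12\log(4\pi e\sigma^2).
\]
Hence $\int\varphi^2\,d\tau=2\pi p(0)\ge\pi/(\sigma\sqrt{\pi e})$.
\end{proof}

Let $w$ be a cyclic word in the letters $A$ and $B$ which contains both $AA$ and $BB$. Going around the ring, we find an $AA$ such that the next double letter is $BB$. Up to translation, therefore, $w=A(AB)^kB\,v$, where $k\ge1$ and $v$ is a word in $A,B$, possibly empty. In the same way $w$ contains a factor $B(BA)^kA$, possibly with another $k$.

\begin{definition}
A {\bf move} at the pair $(A,B)$ is one of the replacements
\[
A(AB)^kB\to(AB)^{k+1},\qquad B(BA)^kA\to(BA)^{k+1},\qquad k\ge1.
\]
\end{definition}

A move preserves the numbers of $A$'s and $B$'s. It lowers the number of $AA$'s and the number of $BB$'s by one each.

\begin{theorem}\label{thm:move}
For every Christoffel pair there is $\gamma(A,B)>0$, depending only on the pair and on $U$, with the following property. Every cyclic word $w$ in $A,B$ which contains both $AA$ and $BB$ admits a move $w\to w'$ with
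\[
E(w)-E(w')\ge\gamma(A,B).
\]
If $(A,B)\ne(0,1)$, this move also satisfies $E(w)-E(w')\le U^2(U+4)\,4^{-|AB|}$.
\end{theorem}

\begin{proof}
For the pair $(0,1)$ let $z_0=U/2$. For any other pair take $z_0$ from Lemma \ref{lem:critical}, and interchange the names of $A$ and $B$ if necessary, so that $x(z_0)\ge3$ and $y(z_0)\ge5$. Write $w=A(AB)^kBv$ and $w'=(AB)^{k+1}v$. Up to translation,
\[
w=(AB)^k\,BvA,\qquad w'=(BA)^k\,BvA .
\]
By Lemma \ref{lem:gap}(ii),
\[
E(w)=-N(w)z_0+\tfrac12\tr(h_w+z_0)-\tfrac12\tr|h_w+z_0|,
\]
and likewise for $w'$. The first two terms are the same for both words. Since $\int\log|1+s/(i\tau)|\,d\tau=\pi|s|$ for real $s$, we obtain
\begin{equation}\label{eq:gain}
E(w)-E(w')=\frac1{2\pi}\int\log\Bigl|\frac{P_{w'}(z)}{P_w(z)}\Bigr|\,d\tau,\qquad z=z_0+i\tau .
\end{equation}
From now on $z$ is on this line, $S_j$ stands for $S_j(t)$, and $Z=M(BvA)$. The Cayley--Hamilton theorem gives
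\begin{equation}\label{eq:PP}
\begin{aligned}
P_w&=S_{k-1}\tr\bigl(M(AB)Z\bigr)-S_{k-2}\tr Z\mp2,\\
P_{w'}&=S_{k-1}\tr\bigl(M(BA)Z\bigr)-S_{k-2}\tr Z\mp2,
\end{aligned}
\end{equation}
with the same sign in both lines.

\medskip\noindent
1) \emph{The pair $(0,1)$.} Here we show that the integrand in \eqref{eq:gain} is positive. We have $U-z=\bar z$ and $t=|z|^2+2\ge6$. Hence $S_{k-1}\ge1$ and $s:=S_{k-2}/S_{k-1}\in[0,\frac15]$. Also
\[
M(01)=\begin{pmatrix}|z|^2+1&z\\ \bar z&1\end{pmatrix},\qquad
M(10)=\begin{pmatrix}|z|^2+1&-\bar z\\ -z&1\end{pmatrix}.
\]
We build the first column of $Z=M(1v0)$ letter by letter from the right. Let $\xi$ be the ratio of its second entry to its first; initially $\xi=0$. The letter $0$ multiplies the first entry by $z-\xi$ and replaces $\xi$ by $1/(z-\xi)$. The letter $1$ multiplies it by $\bar z+\xi$ and replaces $\xi$ by $-1/(\bar z+\xi)$. As $\re z\ge2$, induction shows that $|\xi|\le1$ and that every factor has real part at least $1$. The rightmost $0$ contributes the factor $z$. The rightmost $1$ acts when $\re\xi>0$, so its factor also has modulus at least $2$. Hence $|Z_{11}|\ge4$. Treating the first row in the same way, and using $\det Z=1$, we find
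\[
Z=Z_{11}\begin{pmatrix}1&-r\\-l&lr+Z_{11}^{-2}\end{pmatrix},\qquad
l=\frac1{\bar z+\xi},\quad r=\frac1{z+\xi'},\quad|\xi|,|\xi'|\le1 .
\]
Substituting in \eqref{eq:PP},
\[
\frac{P_w}{S_{k-1}Z_{11}}=\Xi-\tfrac U2(l+r),\qquad
\frac{P_{w'}}{S_{k-1}Z_{11}}=\Xi+\tfrac U2(l+r),
\]
where
\[
\Xi=|z|^2+1-s-i\tau(l-r)+(1-s)lr+\varepsilon,\qquad|\varepsilon|\le\tfrac1{16}+\tfrac12=\tfrac9{16}.
\]
Since $\re(1/l)\ge1$, $|z|-1\le|1/l|\le|z|+1$ and $\tau^2\le|z|^2-4$, we have
\[
\re l\ge\frac{|l|}{|z|+1}\ge\frac1{(|z|+1)^2},\qquad
|\tau l|\le\frac{\sqrt{|z|^2-4}}{|z|-1}\le\frac2{\sqrt3},
\]
and the same bounds hold for $r$. Furthermore,
\begin{align*}
\re\bigl[-i\tau(l-r)(\bar l+\bar r)\bigr]&=2\tau(\im l\,\re r-\re l\,\im r)\ge-\tfrac4{\sqrt3}\re(l+r),\\
\re\bigl[lr(\bar l+\bar r)\bigr]&=|l|^2\re r+|r|^2\re l>0 .
\end{align*}
As $|z|\ge2$, we conclude that
\[
\re\bigl[\Xi(\bar l+\bar r)\bigr]\ge\Bigl(|z|^2+\tfrac45-\tfrac4{\sqrt3}-\tfrac9{16}(|z|+1)\Bigr)\re(l+r)\ge\frac1{(|z|+1)^2}.
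\]
On the other hand, $|P_w/(S_{k-1}Z_{11})|\le|z|^2+2|z|+3$. Therefore
\[
\Bigl|\frac{P_{w'}}{P_w}\Bigr|^2\ge1+\frac{2U}{(|z|+1)^2(|z|^2+2|z|+3)^2}.
\]
This bound does not depend on $k$ or $v$, and \eqref{eq:gain} gives $\gamma(0,1)>0$.

\medskip\noindent
2) \emph{The other pairs.} By Lemmas \ref{lem:critical} and \ref{lem:osc}, on the whole line
\[
|x|\ge3,\qquad|y|\ge5,\qquad|t|\ge\tfrac72U\ge14 .
\]
Let $\lambda+1/\lambda=x$ with $|\lambda|>1$, and put $\alpha=\lambda^{-2}$. Then $|\alpha|\le\Lambda(3)^{-2}<0.146$. Define $\beta,\delta,\kappa$ by
\[
\beta+\delta=y,\qquad\lambda\beta+\delta/\lambda=t,\qquad\kappa=\frac U{\lambda-1/\lambda}.
\]
Equation \eqref{eq:fricke} says that $\beta\delta+\kappa^2=1$. By Fricke's theorem we may replace $M(A)$ and $M(B)$, in \eqref{eq:PP} and in the definition of $Z$, by the symmetric matrices
\[
M(A)=\lambda\begin{pmatrix}1&0\\0&\alpha\end{pmatrix},\qquad
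M(B)=\begin{pmatrix}\beta&i\kappa\\i\kappa&\delta\end{pmatrix}.
\]

\begin{lemma}\label{lem:small}
On the whole line $\beta\ne0$, and $\eta=\delta/\beta$, $g=i\kappa/\beta$ satisfy
\[
|\alpha\eta|\le0.0263,\qquad|g|^2\le0.12,\qquad|\beta|^{-2}\le0.056,\qquad|\lambda\beta|\ge13.6 .
\]
\end{lemma}

\begin{proof}
Consider the closed set of those $\tau$ for which $|\delta|\le0.18|\beta|$. It is not empty: as $\tau\to\infty$ we have $\lambda\sim x$ and $t\sim xy$, so $\beta\sim y$ and $\delta/\beta\to0$. On this set $\beta\ne0$, because $y\ne0$, and
\begin{equation}\label{eq:ident}
y=\beta(1+\eta),\quad t=\lambda\beta(1+\alpha\eta),\quad
g=\frac{iU(1+\alpha\eta)}{t(1-\alpha)},\quad\eta=g^2+\beta^{-2}.
\end{equation}
There $|\alpha\eta|\le0.0263$, and the first three identities give
\[
|\beta|\ge\frac5{1.18},\qquad|\lambda\beta|\ge\frac{14}{1.0263},\qquad|g|\le\frac27\cdot\frac{1.0263}{0.854}.
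\]
These imply the stated bounds on the set. The last identity then gives $|\eta|\le0.176$. So the set is also open, and it is all of $\R$.
\end{proof}

\begin{lemma}\label{lem:Z}
Let $j\ge1$ be the number of consecutive $A$'s at the end of $BvA$. Then $|Z_{11}|\ge|\lambda\beta|$ and
\[
Z=Z_{11}\begin{pmatrix}1&gr\\gl&c\end{pmatrix},\qquad
|l-1|\le0.07,\quad|r-\alpha^j|\le0.07|\alpha|^j,\quad|c|\le0.03 .
\]
\end{lemma}

\begin{proof}
Again we build the first column from the right, writing the ratio of its entries as $gl$; initially $l=0$. The letter $A$ multiplies the first entry by $\lambda$ and replaces $l$ by $\alpha l$. The letter $B$ multiplies it by $\beta(1+g^2l)$ and replaces $l$ by
\[
\frac{1+\eta l}{1+g^2l}=1+\frac{\beta^{-2}l}{1+g^2l}.
\]
If $|l|\le1.07$, then $|1+g^2l|\ge0.87$, and the last fraction has modulus less than $0.07$. So $|l|\le1.07$ throughout, and $|l-1|\le0.07$ after each $B$. All the factors have modulus greater than $1$. The rightmost $A$ contributes $\lambda$ and the rightmost $B$ contributes $\beta$, whence $|Z_{11}|\ge|\lambda\beta|$. The transpose of $Z$ belongs to the reversed word, which begins with $A^jB$. This gives the bound on $r$. Finally, $\det Z=1$ means that $c=g^2lr+Z_{11}^{-2}$, so $|c|\le0.021+0.006$.
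\end{proof}

We return to \eqref{eq:PP}. Since
\[
M(BA)=\lambda\beta\begin{pmatrix}1&g\alpha\\g&\alpha\eta\end{pmatrix}=M(AB)^{T},
\]
we get
\[
P_{w'}-P_w=-S_{k-1}\lambda\beta Z_{11}\,g^2(1-\alpha)(l-r),\qquad
P_{w'}=S_{k-1}\lambda\beta Z_{11}\,\Omega,
\]
where
\[
\Omega=1+g^2(\alpha l+r)+\alpha\eta c-\frac{S_{k-2}}{S_{k-1}}\cdot\frac{1+c}{\lambda\beta}\mp\frac2{S_{k-1}\lambda\beta Z_{11}}.
\]
From $|t|\ge14$ we have $|S_{k-1}|\ge\max(1,13|S_{k-2}|)$. So the last two lemmas give, term by term,
\[
|\Omega-1|\le0.038+0.001+0.006+0.011=0.056 .
\]
By the formula for $g$ in \eqref{eq:ident},
\[
\zeta:=1-\frac{P_w}{P_{w'}}=\frac{U^2}{t^2}\cdot\frac{l-r}{1-\alpha}\cdot\frac{(1+\alpha\eta)^2}{\Omega}.
\]
We compare $\zeta$ with
\[
\zeta_0=\frac{U^2}{t^2}\,G,\qquad G=1+\alpha+\dots+\alpha^{j-1}.
\]
We have $|G|\le1/0.854<1.171$, and
\[
\Bigl|\frac{l-r}{1-\alpha}-G\Bigr|\le\frac{0.07\cdot1.146}{0.854}<0.094,\qquad
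\Bigl|\frac{(1+\alpha\eta)^2}{\Omega}-1\Bigr|\le\frac{0.054+0.056}{0.944}<0.12 .
\]
Since $0.094+1.265\cdot0.12<0.25$, it follows that
\begin{equation}\label{eq:zeta}
|\zeta-\zeta_0|\le0.25\,\frac{U^2}{|t|^2},\qquad
|\zeta|,\ |\zeta_0|\le1.43\,\frac{U^2}{|t|^2}<0.12 .
\end{equation}
Consequently
\begin{equation}\label{eq:logs}
\bigl|\log(1-\zeta)-\log(1-\zeta_0)\bigr|\le\frac{|\zeta-\zeta_0|}{0.88}\le0.29\,\frac{U^2}{|t|^2}.
\end{equation}

By Lemma \ref{lem:osc}, $1/x$ and $1/t$ are positive definite functions of $\tau$. Such functions are closed under sums, products and limits. The expansion $1/\lambda=x^{-1}+x^{-3}+2x^{-5}+\cdots$ has the Catalan numbers as coefficients and converges for $|x|>2$. Hence $\alpha$ and $\zeta_0$ are positive definite, and so is
\[
-\log(1-\zeta_0)-\frac{U^2}{t^2}=\frac{U^2}{t^2}(G-1)+\sum_{n\ge2}\frac{\zeta_0^n}{n}.
\]
This function is continuous and integrable, so its integral is non-negative. Now we use $t'(z_0)=0$. As $1/\sqrt{\pi e}>0.34$, Lemma \ref{lem:osc} gives
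\[
-\int\log|1-\zeta_0|\,d\tau\ge U^2\int\frac{d\tau}{t^2}\ge0.34\,U^2\int\frac{d\tau}{|t|^2}.
\]
Together with \eqref{eq:gain} and \eqref{eq:logs}, this yields
\[
E(w)-E(w')=-\frac1{2\pi}\int\log|1-\zeta|\,d\tau\ge\frac{U^2}{40\pi}\int\frac{d\tau}{|t|^2}=:\gamma(A,B)>0 .
\]

For the upper bound, \eqref{eq:zeta} gives $|\log(1-\zeta)|\le2U^2/|t|^2$. By Lemma \ref{lem:osc} the gain is at most $U^2/(\sigma t(z_0)^2)$. The zeros of $t$ lie in $[-2,U+2]$, and so does its critical point $z_0$. Thus $\sigma\ge1/(U+4)$. Finally, $t(z_0)\ge2^{|AB|}$ by Lemma \ref{lem:critical}.
\end{proof}

\section{Ground states of the Falicov--Kimball chain}

We now apply the moves in the order given by the Christoffel tree. We start with finite systems.

\begin{theorem}\label{thm:ring}
Let $U\ge4$ and $0\le N\le L$. Among the configurations of $N$ ions on a ring of $L$ sites, the neutral energy is minimized exactly by the translates of the most homogeneous configuration.
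\end{theorem}

\begin{proof}
Any configuration is a cyclic word in the pair $(0,1)$. Suppose that we have a cyclic word in a pair $(A,B)$. If it uses only one of the two letters, we stop. Otherwise we apply Theorem \ref{thm:move} until $AA$ or $BB$ has disappeared. If there is no $BB$, every $B$ is preceded by an $A$, and we have a cyclic word in $(A,AB)$. If there is no $AA$, we have a cyclic word in $(AB,B)$. We then repeat the step with the new pair.

The number of letters decreases whenever the pair changes, so the procedure stops. It stops at a translate of a power of the Christoffel word of density $N/L$. Every move has strictly lowered the energy. If no move was made, the initial configuration was already of this form.
\end{proof}

We call this procedure the {\bf reduction} of the ring. The pairs at which both letters occur are exactly those with $\rho_A<N/L<\rho_B$, so they depend only on the density. Since $\gamma(A,B)$ does not depend on the ring, we can pass to infinite volume.

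\begin{theorem}\label{thm:measure}
Let $U\ge4$ and $\rho\in[0,1]$. For every word $v$ forbidden at density $\rho$ there is $c_v>0$ such that every translation-invariant probability measure $\mu$ of density $\rho$ satisfies
\begin{equation}\label{eq:peierls}
\cE(\mu)-\cE_*(\rho)\ge c_v\,\mu[v].
\end{equation}
Consequently $\mu_\rho$ is the unique ground-state measure of density $\rho$. It is Sturmian if $\rho$ is irrational.
\end{theorem}

\begin{proof}
The cases $\rho=0,1$ are trivial. Take rings $w^{(n)}$ converging to $\mu$. If $\rho$ is rational, we may assume that they have density exactly $\rho$, by repeating each word and changing a vanishing fraction of its letters.

We claim that there is a finite list of pairs, independent of $n$, such that for large $n$ the reduction of $w^{(n)}$ begins with these pairs, and $v$ no longer occurs once they have been treated. For rational $\rho$ we take all the pairs with $\rho_A<\rho<\rho_B$.

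For irrational $\rho$ these pairs form an infinite path, along which $\rho_A$ and $\rho_B$ tend to $\rho$. In a concatenation of $A$'s and $B$'s, give each site the weight $\rho_A$ or $\rho_B$, according to the block it lies in. By \eqref{eq:prefix}, the number of ions in an initial segment minus the weight of the segment lies in $(-1,0]$. So every factor $u$ satisfies
\[
\bigl|N(u)-\rho|u|\bigr|<1+|u|(\rho_B-\rho_A).
\]
On the other hand $\bigl|N(v)-\rho|v|\bigr|>1$, since $\rho$ is irrational. Hence, for a pair far enough along the path, $v$ occurs in no concatenation of $A$'s and $B$'s. For large $n$ the density of $w^{(n)}$ lies in $(\rho_A,\rho_B)$, so its reduction reaches this pair. This proves the claim.

Let $\gamma$ be the least $\gamma(A,B)$ and $q$ the greatest $|AB|$ on the list. The rings before and after a move both contain the block $(AB)^k$ (or $(BA)^k$) and the block outside the replaced factor. Only $|AB|$ sites belong to neither block. So a move changes the number of occurrences of $v$ by at most $q+2|v|$. If $v$ occurs $K_n$ times in $w^{(n)}$, at least $K_n/(q+2|v|)$ moves are therefore made at pairs on the list. All later moves lower the energy as well. For the final configuration $w_*^{(n)}$ we get
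\[
E(w^{(n)})-E(w_*^{(n)})\ge\frac{\gamma K_n}{q+2|v|}.
\]
The rings $w_*^{(n)}$ converge to $\mu_\rho$. Dividing by the length and using \eqref{eq:limit}, we obtain \eqref{eq:peierls}. Thus $\mu_\rho$ is a minimizer. Any minimizer gives probability zero to all forbidden words, and hence equals $\mu_\rho$.
\end{proof}

\begin{remark}
Let $0<\rho<1$. Take a convex combination of the inequalities \eqref{eq:peierls} with positive weights, and use Remark \ref{rem:distances}. We find constants $J_0>0$ and $J_d>0$ such that, for all $\mu$ of density $\rho$,
\[
\cE(\mu)-\cE_*(\rho)\ge J_0\,\mu\bigl[0^{\lceil1/\rho\rceil}\bigr]+\sum_{d\text{ forbidden}}J_d\,\mu(w_0=w_d=1).
\]
The right-hand side is the energy per site of the non-frustrated Hamiltonian of \cite{EKM}.
\end{remark}

Finally we let the numbers of particles vary. Take any electron chemical potential $\nu_e\in[2-U,-2]$ and any ion chemical potential $\nu_i$, and put $\nu=\nu_e+\nu_i$. For given $w$, the least grand-canonical energy of the electrons and ions is $E(w)-\nu N(w)$. The ground-state measures are thus the minimizers of $\cE(\mu)-\nu\rho(\mu)$ among all translation-invariant measures.

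\begin{theorem}\label{thm:stairs}
Let $U\ge4$. For every $\nu\in\R$ there is exactly one ground-state measure, and it has the form $\mu_{\rho(\nu)}$. The function $\rho(\nu)$ is continuous, non-decreasing and onto $[0,1]$. It takes every rational value on an interval of positive length. The set of $\nu$ at which it is irrational has Hausdorff dimension zero.
\end{theorem}

\begin{proof}
A proper mixture of two different measures $\mu_{\rho_1}$ and $\mu_{\rho_2}$ is not ergodic, so it is not of the form $\mu_\rho$. By Theorem \ref{thm:measure}, the continuous function $\cE_*$ is therefore strictly convex. Hence $\cE_*(\rho)-\nu\rho$ has a unique minimizer $\rho(\nu)$, which is continuous and non-decreasing in $\nu$, and $\mu_{\rho(\nu)}$ is the only ground-state measure. A value $\rho\in(0,1)$ is taken exactly for $\nu$ between the one-sided derivatives $D^-\cE_*(\rho)$ and $D^+\cE_*(\rho)$.

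Let $\rho\in(0,1)$ be rational, with Christoffel word $C=AB$ of length $q$. The Christoffel words $AC^n$ and $C^nB$ have lengths $q_-,q_+$ and densities $\rho_\pm=\rho\pm1/(qq_\pm)$. The ring $(AC^n)^m(C^nB)^m$ contains $AA$ and $BB$ exactly $m$ times each, and $m$ moves turn it into a power of $C$. Dividing the gain by $m$ and letting $m\to\infty$, we get from \eqref{eq:limit}
\[
q_-\bigl(\cE_*(\rho_-)-\cE_*(\rho)\bigr)+q_+\bigl(\cE_*(\rho_+)-\cE_*(\rho)\bigr)\ge\gamma(A,B).
\]
As $n\to\infty$, this becomes $D^+\cE_*(\rho)-D^-\cE_*(\rho)\ge q\gamma(A,B)>0$.

Next, for a pair with $C=AB$, put
\[
b(A,B)=|A|\,\cE_*(\rho_A)+|B|\,\cE_*(\rho_B)-|C|\,\cE_*(\rho_C)\ge0 .
\]
The ring $A^mB^m$ is turned into $C^m$ by $m-1$ moves. So the upper bound in Theorem \ref{thm:move} gives $b(A,B)\le K4^{-|C|}$, with $K$ depending only on $U$. We enlarge $K$ to include the pair $(0,1)$.

Let $s(A,B)$ be the slope of the chord of $\cE_*$ over $[\rho_A,\rho_B]$. At $\rho_C$ the graph lies $b(A,B)/|C|$ below this chord. Therefore
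\[
s(A,B)-s(A,C)=|A|\,b(A,B),\qquad s(C,B)-s(A,B)=|B|\,b(A,B).
\]
The slopes $s(A,A^nB)$ tend to $D^+\cE_*(\rho_A)$ and the slopes $s(AB^n,B)$ tend to $D^-\cE_*(\rho_B)$. Summing the increments along these two paths, we obtain
\begin{equation}\label{eq:cover}
D^-\cE_*(\rho_B)-D^+\cE_*(\rho_A)\le2K\sum_{n\ge|C|}n4^{-n}.
\end{equation}
For the pair $(0,1)$ this shows that $D^+\cE_*(0)$ and $D^-\cE_*(1)$ are finite. So the values $0$ and $1$ are taken on half-lines.

Fix an integer $Q\ge1$. Every irrational density lies in $(\rho_A,\rho_B)$ for a pair with $|A|,|B|\le Q<|AB|$, and there are at most $Q^2$ such pairs. By \eqref{eq:cover}, the set of $\nu$ with irrational $\rho(\nu)$ is covered by at most $Q^2$ intervals of length $O(Q4^{-Q})$. Letting $Q\to\infty$, we see that its Hausdorff dimension is zero.
\end{proof}

Let us place these theorems among related results. For classical lattice gases with convex repulsive pair interactions, most homogeneous ground states and complete staircases were found in \cite{Hub,BB,Aub}. A convex pair interaction also describes the neutral Falicov--Kimball chain to leading order at low density \cite{GLM}. This does not decide the question, since many-body corrections at short distances can exceed the pair terms at long distances which select a Sturmian sequence. The thresholds in \cite{Lem} depend on $q$ because the expansion in $1/U$ must be carried to an order which grows with $q$. In our proof the shorter scales are contained exactly in the polynomial $t$.

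Reversing a block in order to increase a trace is a known device. It is used in \cite{BTV,HMST} to show that Sturmian words maximize the growth of products of certain non-negative matrices, a phenomenon discovered in \cite{BoMa}. There the comparison is made for one fixed pair of real matrices. Here the matrices are complex and depend on the energy, and what we compare is the integral \eqref{eq:gain}. Writing the electronic energy as the trace of an absolute value goes back to \cite{KL}.

Schr\"odinger operators with Sturmian potentials, of which the Fibonacci Hamiltonian is the best known, are standard models for electrons in a quasicrystal. Their spectra are Cantor sets of measure zero \cite{BIST}. In that theory the potential is prescribed. By Theorem \ref{thm:measure}, for $U\ge4$ it is also the arrangement of ions which the electrons themselves select.

\section{Discussion}

We have determined the neutral ground states of the Falicov--Kimball chain for all $U\ge4$, on every ring and at every density in infinite volume, and we have shown that the staircase is complete. For uncountably many chemical potentials the unique ground-state measure is non-periodic. This cannot happen in a classical lattice gas on $\Z$ with finite-range interactions \cite{RS}.

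We do not claim that $4$ is the optimal threshold. Some restriction is expected: numerical and perturbative studies \cite{GUJ,FGM} find phase separation in the neutral chain at low densities when $U$ is below about $2/\sqrt3$. For $U<4$ the two bands overlap, and there is no Fermi level common to all configurations, so already the first step of the reduction needs another argument. We have also not treated non-neutral chains, for which \cite{GUJ} predicts most homogeneous arrangements of molecules made of several ions.

\end{document}
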